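\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath,mathrsfs}

\newcommand{\ep}{\varepsilon}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{On distinct zeros of modular $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a holomorphic newform of squarefree level and trivial character, and assume the Riemann Hypothesis (RH) for $L(s,f)$. We prove that more than half of the zeros of $L(s,f)$ are distinct. The proportion obtained is $0.513$, and it follows that at least $2.6\%$ of the zeros are simple. The proof counts distinct zeros as the winding number of an inner function, and requires no mean values taken over zeros.
\end{abstract}
\maketitle

\section{Introduction}

The non-real zeros of a primitive $L$-function are expected to be simple. A great deal is known in this direction for the Riemann zeta-function, but the usual methods lose most of their force in degree two. This paper offers a different method for that case.

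For a given $L$-function, write $N(T)$ for the number of zeros $\rho=\beta+i\gamma$ with $0<\gamma\le T$, counted according to their multiplicity $m(\rho)$. Among these let $N^*(T)$ count the simple zeros and $N_d(T)$ the distinct ones, and put
\[
\kappa^*=\liminf_{T\to\infty}\frac{N^*(T)}{N(T)},\qquad
\kappa_d=\liminf_{T\to\infty}\frac{N_d(T)}{N(T)}.
\]

For $\zeta(s)$, Montgomery \cite{M} obtained $\kappa^*\ge2/3$ on RH from pair correlation, a bound which is now unconditional \cite{AF}. Conrey, Ghosh and Gonek \cite{CGG} reached $19/27$ by mollifying $\zeta'(\rho)$, and Bui and Heath-Brown \cite{BHB} showed that RH alone suffices for this. By combining the two methods, Xu \cite{X} has recently proved $\kappa^*\ge0.7127$ and $\kappa_d\ge0.8536$ on RH.

For the $L$-function of a cusp form, the mollified sums over zeros in \cite{BHB,CGG} have not been evaluated. Pair correlation is available \cite{MP}, but only in half the range. With the Fej\'er kernel it gives $\sum_{0<\gamma\le T}m(\rho)\le(13/6+o(1))N(T)$. This leads to $\kappa_d\ge17/36$ and says nothing about simple zeros. Infinitely many simple zeros were found by Conrey and Ghosh \cite{CG} for Ramanujan's $\Delta$, and by Booker \cite{Bo} for all holomorphic newforms, and de Faveri \cite{dF} obtained a power of $T$. On RH, Milinovich and Ng \cite{MN} proved that $N^*(T)\gg T(\log T)^{-\ep}$. None of these results excludes the possibility that almost every zero is double, in which case $\kappa_d=1/2$. We show that $\kappa_d$ lies beyond this threshold.

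\begin{theorem}
Let $f$ be a holomorphic newform of even weight, squarefree level and trivial character. If RH holds for $L(s,f)$, then
\[
\kappa_d\ge0.513.
\]
\end{theorem}

\begin{corollary}
Under the same hypotheses,
\[
\kappa^*\ge0.026.
\]
\end{corollary}

To deduce the corollary, note that $N(T)\ge N^*(T)+2(N_d(T)-N^*(T))$, whence $\kappa^*\ge2\kappa_d-1$. These bounds are far from the expected value $1$, and our argument does not improve the known constants for $\zeta(s)$.

The idea is as follows. On RH a M\"obius transform $S$ of the logarithmic derivative of the completed $L$-function is unimodular on the critical line. It makes one revolution for each zero, whatever the multiplicity. Hence $N_d(T)$ controls the mean frequency of $S$. The frequencies below $\log T$ can be computed from the primes. The rest are unknown, and could a priori all lie just above $\log T$. However, $S$ satisfies an algebraic identity which forces it to correlate with a mollified $L$-function, and the spectrum of the latter is known to be spread out. This pushes up the mean frequency of $S$.

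Several ingredients are classical. The combination of an $L$-function with its derivative goes back to Levinson \cite{Le}, and the associated inner function appears in work of Lagarias \cite{La}. The expression of a winding number through Fourier coefficients is discussed by Brezis \cite{Br}. Our treatment of low frequencies resembles a computation of Farmer, Gonek and Lee \cite{FGL}. The one deep input is the twisted second moment of $L(s,f)$, due to Bernard \cite{Be} and to Andersen and Thorner \cite{AT}.

Throughout, $\LL=\log T$, and implied constants may depend on $f$ and on any fixed test functions.

\section{The setup}

Let $f$ have weight $\ell$ and level $q$. Write
\[
L(s)=L(s,f)=\sum_{n\ge1}\frac{\lambda(n)}{n^s},\qquad
\frac1{L(s)}=\sum_{n\ge1}\frac{\mu_f(n)}{n^s},
\]
normalised so that the critical line is $\re s=1/2$. The coefficients are real, and $|\lambda(p)|\le2$ by Deligne's theorem. The completed function is
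\[
\xi(s)=\Big(\frac{\sqrt q}{2\pi}\Big)^s\Gamma\Big(s+\frac{\ell-1}2\Big)L(s),
\]
and $N(T)\sim T\LL/\pi$. We assume RH for $L(s)$ from now on.

Fix the constants
\[
\vartheta=0.195,\qquad c=\frac1{2-\vartheta},\qquad \eta=2c^2(1-\vartheta),
\]
noting that $\vartheta<25/128$. Define
\begin{equation}\label{Sdef}
\mathcal S(s)=\frac{\xi'(s)-(1-\vartheta)\LL\xi(s)}{\xi'(s)+(1-\vartheta)\LL\xi(s)},
\qquad S(t)=\mathcal S(\tfrac12+it).
\end{equation}
Let $w\ge0$ be smooth, with compact support in $(1,2)$ and $\int w=1$. For functions of $t$ we put
\[
\langle A,A'\rangle=\frac1T\int A(t)\overline{A'(t)}\,w\Big(\frac tT\Big)dt,\qquad
\|A\|^2=\langle A,A\rangle,\qquad A_x(t)=A\Big(t+\frac x\LL\Big).
\]
Our aim is a lower bound for
\[
D(T)=\frac{2\pi}{T\LL}\sum_{\gamma\ \mathrm{distinct}}w\Big(\frac\gamma T\Big).
\]
This would tend to $2$ if all the zeros were simple, and to $1$ if all were double.

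\begin{lemma}\label{L1}
We have $|S(t)|=1$ for all real $t$, and $\|S_x-S_{x'}\|^2\ll|x-x'|$ for bounded $x,x'$. Moreover
\[
\int_{-\infty}^\infty\|S_x-S\|^2\frac{dx}{x^2}=2\pi D(T)+o(1).
\]
\end{lemma}

Next let $g$ be a real smooth function with compact support in $(-\infty,\vartheta]$ and with $g(0)=1$. We introduce the mollifier
\[
B(s)=\sum_{h\ge1}\frac{\mu_f(h)}{h^s}\,g\Big(\frac{\log h}\LL\Big)
\]
and set, with $s=\frac12+it$,
\[
X(t)=c\Big(\vartheta L(s)+\frac{L'(s)}\LL\Big)B(s).
\]
We also write
\[
K(u,v)=c\big(g(u)+(\vartheta-v)g'(u)\big).
\]

\begin{lemma}\label{L2}
For each fixed real $x$ we have, as $T\to\infty$,
\begin{equation}\label{XX}
\langle X_x,X\rangle\to c^2\vartheta^2+\int_0^\vartheta\!\!\int_0^2K(u,v)^2e^{-ix(u+v)}\,dv\,du.
\end{equation}
Furthermore
\begin{equation}\label{SX}
\langle S,X\rangle\to1.
\end{equation}
\end{lemma}

Choose a sequence of values of $T$ along which $D(T)$ tends to its lower limit $D$. By Lemmas \ref{L1} and \ref{L2} and the Arzel\`a--Ascoli theorem, we may pass to a subsequence on which $\langle A_x,A'\rangle$ converges to a continuous function of $x$ for all $A,A'\in\{S,X\}$. All limits below are taken along this subsequence.

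Since RH gives $X(t)\ll T^{\vartheta/2+\ep}$ for $t\asymp T$, a change of variable shows that
\[
\langle A_x,A'_{x'}\rangle=\langle A_{x-x'},A'\rangle+o(1).
\]
The $2\times2$ matrix of limits is therefore a positive definite function of $x$. By Bochner's theorem there is a positive semidefinite matrix of finite measures $m_{AA'}$ on $\mathbb R$ such that
\begin{equation}\label{Boch}
\langle A_x,A'\rangle\to\int e^{-i\alpha x}\,dm_{AA'}(\alpha).
\end{equation}
In this normalisation $n^{-it}$ has frequency $\alpha=\log n/\LL$. The measures involving $S$ can be determined for $\alpha<1$.

\begin{lemma}\label{L3}
On $(-\infty,1)$ the measure $m_{SS}$ consists of a mass $c^2\vartheta^2$ at $0$, together with the density
\[
\eta^2\sum_{j\ge1}\frac{j!\,c^{2j-2}}{(2j-1)!}\,\alpha^{2j-1}\qquad(0<\alpha<1).
\]
Moreover, with $J_0$ the usual Bessel function,
\[
m_{SX}\big((-\infty,1)\big)=c^2\vartheta^2+\eta\int_0^\vartheta\!\!\int_0^{1-u}e^{c(v-u)}J_0(2c\sqrt{uv})\,K(u,v)\,dv\,du.
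\]
\end{lemma}

We now show how the theorem follows from these lemmas. As $|S|=1$, the measure $m_{SS}$ has total mass $1$. We have $\int|1-e^{-i\alpha x}|^2x^{-2}dx=2\pi|\alpha|$, so Lemma \ref{L1} and Fatou's lemma give
\begin{equation}\label{deg}
D\ge\int|\alpha|\,dm_{SS}(\alpha).
\end{equation}
Take $\tau=1/80$ and define
\[
C_1=\int_{\alpha<1}(1-\tau-\alpha)\,dm_{SS},\qquad
C_2=m_{SX}\big((-\infty,1)\big),\qquad
C_3=\int_{\alpha\ge1}\frac{dm_{XX}}{\alpha-1+\tau}.
\]
By \eqref{SX} we have $m_{SX}([1,\infty))=1-C_2$. Cauchy's inequality for the matrix of measures then yields
\[
(1-C_2)^2\le C_3\int_{\alpha\ge1}(\alpha-1+\tau)\,dm_{SS}.
\]
On writing $\alpha=(1-\tau)+(\alpha-1+\tau)$ in \eqref{deg} we conclude that
\begin{equation}\label{main}
D\ge1-\tau-C_1+\frac{(1-C_2)^2}{C_3}.
\end{equation}

Lemmas \ref{L2} and \ref{L3} give $C_1,C_2,C_3$ explicitly. The resulting expressions are continuous as $g$ and $g'$ vary in $L^2[0,\vartheta]$. We may therefore use \eqref{main} with $g(u)=1-u/\vartheta$, for which $K(u,v)=c(v-u)/\vartheta$.

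Firstly we have
\[
C_1=(1-\tau)c^2\vartheta^2+\eta^2\sum_{j\ge1}j!\,c^{2j-2}\Big(\frac1{(2j+1)!}-\frac\tau{(2j)!}\Big)<0.0519,
\]
since $c^2\vartheta^2<0.011672$, $\eta^2<0.2442$, and the series is less than $0.16532$.

Secondly, we can only increase $C_2$ by replacing $J_0$ by $1$. Indeed $K\ge0$ when $v\ge\vartheta$. On the square $[0,\vartheta]^2$, symmetrising in $u$ and $v$ turns $(v-u)e^{c(v-u)}$ into $(v-u)\sinh c(v-u)\ge0$. Thus
\[
C_2\le c^2\vartheta^2+\frac{\eta c}\vartheta\Big(\frac{G(1)-G(1-2\vartheta)}2+G(-\vartheta)\Big),
\]
where
\[
G(z)=\int_0^z(z-y)ye^{cy}\,dy=\frac{(cz-2)e^{cz}+cz+2}{c^3}.
\]
We have $G(1)<0.22156$, $G(0.61)>0.04492$, $G(-0.195)<-0.00117$ and $\eta c/\vartheta<1.404$. Hence $C_2<0.1341$.

Thirdly, with $r=1-\tau-2u$,
\begin{align*}
C_3&=\frac{c^2}{\vartheta^2}\int_0^\vartheta\!\!\int_{1-u}^2\frac{(v-u)^2}{u+v-1+\tau}\,dv\,du\\
&=\frac{c^2}{\vartheta^2}\int_0^\vartheta\Big(r^2\log\frac{1+u+\tau}\tau+(2r+\tau)(1+u)+\frac{(1+u)^2}2\Big)du.
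\end{align*}
Each of the first two terms is a decreasing function times an increasing one, so its mean is at most the product of the two means. Using also the concavity of the logarithm, we find that
\[
C_3\le\frac{c^2}\vartheta\big(0.64074\log88.8+1.5975\times1.0975+0.60384\big)<8.235.
\]

It now follows from \eqref{main} that
\[
D\ge0.9875-0.0519+\frac{0.8659^2}{8.235}>1.0266.
\]
We may choose $w\le1+\ep$, and so
\[
N_d(2T)-N_d(T)\ge1.026\,\frac{T\LL}{2\pi}
\]
for all large $T$. Summing over dyadic ranges and comparing with $N(T)\sim T\LL/\pi$ gives Theorem 1.

\section{Proofs of the lemmas}

Put $R(s)=\LL^{-1}L'(s)/L(s)$. By Stirling's formula
\[
\frac{\xi'}{\xi}(s)=\LL\big(1+\omega(s)+R(s)\big),
\]
where $\omega(s)\ll\LL^{-1}$ and $\omega'(s)\ll T^{-1}$ for $1/2\le\re s\le5/4$ and $\operatorname{Im}s\asymp T$. Thus \eqref{Sdef} becomes
\begin{equation}\label{Sform}
\mathcal S=\frac{\vartheta+\omega+R}{2-\vartheta+\omega+R}
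=1-\frac{2(1-\vartheta)}{2-\vartheta+\omega+R}.
\end{equation}

\subsection{The winding number}

In this subsection we prove Lemma \ref{L1}. The Hadamard product and the functional equation give
\[
\re\frac{\xi'}\xi(s)=\sum_\rho\re\frac1{s-\rho}.
\]
On RH this is positive for $\re s>1/2$, and it vanishes on the critical line away from the zeros. Hence $\mathcal S$ is holomorphic on the closed half-plane $\re s\ge1/2$, where $|\mathcal S|\le1$, with equality on the boundary.

On the critical line we have $\xi'/\xi=-iU(t)$, with $U$ real and $U'(t)=-\sum_\gamma(t-\gamma)^{-2}$. Between consecutive distinct zeros, $U$ therefore decreases from $+\infty$ to $-\infty$. Correspondingly $S$ goes once round the unit circle, monotonically. So $\int_0^t|S'|=2\pi N_d(t)+O(1)$, and partial summation gives
\begin{equation}\label{wind}
\frac1{T\LL}\int|S'(t)|\,w\Big(\frac tT\Big)dt=D(T)+o(1).
\end{equation}
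For $x'<x$ we also have
\[
|S_x(t)-S_{x'}(t)|^2\le2\int_{t+x'/\LL}^{t+x/\LL}|S'|.
\]
Since $\int_0^{3T}|S'|\ll T\LL$, this shows that $\|S_x-S_{x'}\|^2\ll|x-x'|$.

Now fix $s_0=\frac12+it$ and consider
\[
\Phi(s)=\frac{1-\mathcal S(s)\overline{\mathcal S(s_0)}}{(s-s_0)^2}.
\]
This is $O(|s|^{-2})$ at infinity in the half-plane. Its only singularity there is a simple pole at $s_0$, with residue $-\mathcal S'(s_0)\overline{\mathcal S(s_0)}$. The residue is real because $|\mathcal S|=1$ on the line, and non-negative because $|\mathcal S|\le1$ to the right of it. It therefore equals $|S'(t)|$. Integrating up the critical line, indented to the right at $s_0$, we obtain
\[
\mathrm{p.v.}\int_{-\infty}^\infty\frac{1-S(t')\overline{S(t)}}{(t'-t)^2}\,dt'=\pi|S'(t)|.
\]
On taking twice the real part we arrive at the classical identity
\[
\int_{-\infty}^\infty\frac{|S(t')-S(t)|^2}{(t'-t)^2}\,dt'=2\pi|S'(t)|.
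\]
We substitute $t'=t+x/\LL$, average over $t$, and apply \eqref{wind}. This completes the proof of Lemma \ref{L1}.

\subsection{The mollified function}

We turn to Lemma \ref{L2}. By Rankin--Selberg theory, $Z(s)=\sum\lambda(n)^2n^{-s}$ continues to $\re s>1/2$, where its only singularity is a simple pole at $s=1$. Define
\[
Z_{h,k}(z_1,z_2)=\sum_{hm=kn}\frac{\lambda(m)\lambda(n)}{m^{1/2+z_1}n^{1/2+z_2}}.
\]
This is $Z(1+z_1+z_2)$ times a finite Euler product, and so has a meromorphic continuation.

We use the twisted second moment in the following form. Suppose that $h,k\le T^\vartheta$, that $z_1,z_2\ll\LL^{-1}$ and that $|z_1+z_2|\gg\LL^{-1}$. Then
\begin{multline}\label{twist}
\int L(\tfrac12+z_1+it)L(\tfrac12+z_2-it)\Big(\frac kh\Big)^{it}w\Big(\frac tT\Big)dt\\
=\int\Big\{Z_{h,k}(z_1,z_2)+\Big(\frac{qt^2}{4\pi^2}\Big)^{-z_1-z_2}Z_{h,k}(-z_2,-z_1)\Big\}w\Big(\frac tT\Big)dt\\
+O\big((hk)^{1/2}T^{1/2+7/64+\ep}\big).
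\end{multline}
Bernard \cite{Be} obtained this with a weaker dependence on $hk$. The bound stated here for the off-diagonal terms is that of Andersen and Thorner \cite{AT}, with the Kim--Sarnak exponent $7/64$. In those papers the diagonal terms carry the Mellin weight from the approximate functional equation. Moving its line of integration to real part $-1/5$ produces the main terms above, with an admissible error $O(T^{3/5+\ep})$.

We multiply \eqref{twist} by coefficients of size $O(T^\ep(hk)^{-1/2})$ and sum over $h,k\le T^\vartheta$. The total error is $O(T^{2\vartheta+39/64+\ep})=o(T)$. The main terms are handled much as in Young \cite{Y}. By Fourier inversion we may write
\begin{equation}\label{Four}
g(u)=\int_{(2)}\widehat g(b)e^{-bu}\,db,
\end{equation}
with $\widehat g$ decreasing faster than any power on the line $\re b=2$. For $|\re a_i|\le1$ and $\re b_i=2$, a comparison of Euler products shows that
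\begin{multline}\label{Euler}
\sum_{h,k\ge1}\frac{\mu_f(h)\mu_f(k)}{h^{1/2+b_1/\LL}k^{1/2+b_2/\LL}}\,Z_{h,k}\Big(\frac{a_1}\LL,\frac{a_2}\LL\Big)\\
=\frac{Z(1+\frac{a_1+a_2}\LL)\,Z(1+\frac{b_1+b_2}\LL)}{Z(1+\frac{a_1+b_2}\LL)\,Z(1+\frac{a_2+b_1}\LL)}\,
\mathcal A\Big(\frac{a_1}\LL,\frac{a_2}\LL,\frac{b_1}\LL,\frac{b_2}\LL\Big).
\end{multline}
Here $\mathcal A$ is an Euler product which converges absolutely, and is bounded, when its arguments have small real parts. The sum and the quotient are both $1$ when $a_1=b_1$, so $\mathcal A(0,0,0,0)=1$. Consequently \eqref{Euler} tends to
\[
\frac{(a_1+b_2)(a_2+b_1)}{(a_1+a_2)(b_1+b_2)}=1+\frac{(a_1-b_1)(a_2-b_2)}{(a_1+a_2)(b_1+b_2)}.
\]

For bounded $a_i$ with $|a_1+a_2|\gg1$, the expression \eqref{Euler} is $O(|b_1b_2|^C)$ uniformly in $T$, for some constant $C$. To see this, use the Laurent expansion of $Z$ when $|b_1|$ and $|b_2|$ are below a small multiple of $\LL$, and otherwise bound each factor by a power of $\LL$. We may therefore take limits under the integrals arising from \eqref{Four}.

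The second main term in \eqref{twist} is treated in the same way. It has $(-a_2,-a_1)$ in place of $(a_1,a_2)$, and an extra factor tending to $e^{-2(a_1+a_2)}$. Together the two terms produce
\[
1+(a_1-b_1)(a_2-b_2)\int_0^\infty\!\!\int_0^2e^{-(b_1+b_2)u-(a_1+a_2)v}\,dv\,du.
\]
We replace $a_1,b_1$ by $a_1+ix,\,b_1+ix$ and integrate against $\widehat g(b_1)\widehat g(b_2)$. With $s=\frac12+it$, this gives
\begin{multline}\label{shift}
\frac1T\int L\Big(s+\frac{a_1+ix}\LL\Big)B\Big(s+\frac{ix}\LL\Big)L\Big(\bar s+\frac{a_2}\LL\Big)B(\bar s)\,w\Big(\frac tT\Big)dt\\
\to1+\int_0^\vartheta\!\!\int_0^2\big(a_1g(u)+g'(u)\big)\big(a_2g(u)+g'(u)\big)e^{-(a_1+a_2)v-ix(u+v)}\,dv\,du.
\end{multline}
The convergence is uniform on small circles $|a_1|=2|a_2|=\text{constant}$, on which $a_1+a_2+ix\ne0$. Both sides are holomorphic in $a_1$ and $a_2$, so it holds inside these circles too, along with all derivatives. Applying $c^2(\vartheta+\partial/\partial a_1)(\vartheta+\partial/\partial a_2)$ at the origin proves \eqref{XX}. We see also that $\|LB\|\ll1$.

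For \eqref{SX} we introduce
\[
Y(t)=\Big(L(s)+\frac{cL'(s)}\LL\Big)B(s).
\]
The first equality in \eqref{Sform} says that $S\,(Y+c\omega LB)=X+c\omega LB$. Thus $\|SY-X\|\ll\LL^{-1}$. Since $|S|=1$, we deduce that
\[
\langle S,X\rangle=\langle S,SY\rangle+o(1)=\langle1,Y\rangle+o(1).
\]
For $A=X$ or $Y$, let $d_A(n)$ denote the coefficients of the corresponding Dirichlet series. Mellin inversion gives
\begin{equation}\label{long}
A(t)=\sum_{n\ge1}\frac{d_A(n)}{n^{1/2+it}}\,e^{-n/T^{10}}+O(T^{-1})\qquad(T\le t\le2T).
\end{equation}
The terms with $n\ge2$ have negligible mean, by repeated integration by parts. Hence $\langle1,Y\rangle\to d_Y(1)=1$, and Lemma \ref{L2} follows.

\subsection{Reduction of the low frequencies to diagonal sums}

Let $\phi$ be real and smooth, with compact support in $(-\infty,1-\delta]$ for some $\delta>0$. Set
\[
\psi(x)=\frac1{2\pi}\int\phi(\alpha)e^{i\alpha x}\,d\alpha,\qquad
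S^\phi(t)=\int_{-\infty}^\infty S_x(t)\psi(x)\,dx.
\]
By \eqref{Boch} and dominated convergence,
\begin{equation}\label{filter}
\|S^\phi\|^2\to\int\phi^2\,dm_{SS},\qquad
\langle S^\phi,X\rangle\to\int\phi\,dm_{SX}.
\end{equation}

Since $\mathcal S$ is bounded for $\re s\ge1/2$, we may move the path defining $S^\phi$ to $\operatorname{Im}x=-3\LL/4$. Then $\mathcal S$ is evaluated on the line $\re s=5/4$, where $R(s)\ll\LL^{-1}$. On the new path
\[
\psi(x)\ll_M T^{3/4}\LL^M(1+|\re x|)^{-M}
\]
for every $M$, so that the range $|\re x|>T^{1/10}$ is negligible. On the remaining range we may replace $\omega(s)$ in \eqref{Sform} by $\omega(\frac12+it)$, with a total error $O(T^{-1/10})$. We then restore the full path and expand in powers of $R$. Write
\[
R(s)^j=\sum_n\frac{r_j(n)}{n^s},\qquad
R_j^\phi(t)=\sum_n\frac{r_j(n)}{n^{1/2+it}}\,\phi\Big(\frac{\log n}\LL\Big),
\]
and let $c_t=(2-\vartheta+\omega(\frac12+it))^{-1}$. For $T\le t\le2T$ the outcome is
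\begin{equation}\label{expand}
S^\phi(t)=R_0^\phi(t)-2(1-\vartheta)\sum_{j\ge0}(-1)^jc_t^{j+1}R_j^\phi(t)+O(T^{-1/10}).
\end{equation}

We need an estimate which is uniform in $j$. Let $\Lambda^{*j}$ be the $j$-fold convolution of the von Mangoldt function. Deligne's theorem gives $|r_j(n)|\le(2/\LL)^j\Lambda^{*j}(n)$, and induction gives $\Lambda^{*j}(n)\le(\log n)^j$. Hence, for $j\ge1$,
\[
\sum_{n\le T}\frac{r_j(n)^2}n\le\Big(\frac4\LL\Big)^j\sum_{n\le T}\frac{\Lambda^{*j}(n)}n
\le\Big(\frac{4e}\LL\Big)^j\Big|\frac{\zeta'}\zeta\Big(1+\frac j\LL\Big)\Big|^j\le\Big(\frac Cj\Big)^j
\]
with an absolute constant $C$. The mean value theorem for Dirichlet polynomials now shows that $\|R_j^\phi\|\ll(C/j)^{j/2}$. As $c_t=c+O(\LL^{-1})$, we deduce from \eqref{expand} that
\begin{equation}\label{series}
\Big\|S^\phi-c\vartheta R_0^\phi-\eta\sum_{j\ge1}(-c)^{j-1}R_j^\phi\Big\|\to0.
\end{equation}
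The series converges in norm uniformly in $T$, so the limits in \eqref{filter} may be calculated term by term.

The polynomials $R_j^\phi$ have length at most $T^{1-\delta}$. If $n\le T^{1-\delta}$ and $m\ne n$, then $|\log(m/n)|\gg T^{\delta-1}$. All off-diagonal terms are therefore negligible. Using \eqref{long} for $X$, we have
\begin{equation}\label{diag}
\begin{split}
\langle R_j^\phi,R_l^\phi\rangle&=\sum_n\frac{r_j(n)r_l(n)}n\,\phi\Big(\frac{\log n}\LL\Big)^2+o(1),\\
\langle R_j^\phi,X\rangle&=\sum_n\frac{r_j(n)d_X(n)}n\,\phi\Big(\frac{\log n}\LL\Big)+o(1)
\end{split}
\end{equation}
for fixed $j$ and $l$.

\subsection{Deduction of Lemma \ref{L3}}

We first evaluate the sums in \eqref{diag} with the weight $n^{-y/\LL}$, for fixed $y>0$, in place of $\phi$ or $\phi^2$. Consider the two Dirichlet series
\begin{equation}\label{two}
e^{zR(s)}\qquad\text{and}\qquad\frac{L(s+a/\LL)}{L(s+b/\LL)},
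\end{equation}
where $|z|\le1$, $|a|\le y/4$ and $\re b=2$. Each has multiplicative coefficients. The coefficient at a prime $p$ is $\lambda(p)W(\log p/\LL)$, where
\[
W(\alpha)=-z\alpha\qquad\text{and}\qquad W(\alpha)=e^{-a\alpha}-e^{-b\alpha}
\]
respectively. For fixed $b$ each Euler factor is $1+O(\LL^{-1})$ on $\re s=1/10$. The coefficient at $p^k$ is therefore $O(\LL^{-1}p^{k/10})$.

We also have the Rankin--Selberg estimate
\[
\sum_{p\le V}\frac{\lambda(p)^2\log p}p\sim\log V.
\]
If $e_1(n)$ and $e_2(n)$ are the coefficients of any two series of the form \eqref{two}, it follows from the Euler product that
\begin{equation}\label{Lap}
\sum_n\frac{e_1(n)e_2(n)}{n^{1+y/\LL}}\to\exp\Big(\int_0^\infty W_1(\alpha)W_2(\alpha)e^{-y\alpha}\,\frac{d\alpha}\alpha\Big),
\end{equation}
locally uniformly in the parameters.

For the second series in \eqref{two} we have $W(\alpha)\ll e^{y\alpha/4}\min(1,|b|\alpha)$, and its coefficient at $p^k$ is $O(p^{k/10})$ uniformly in $b$. Thus the sum in \eqref{Lap}, even with absolute values inserted, grows at most polynomially in the parameters $b$, uniformly in $T$. We may therefore integrate \eqref{Lap} against $\widehat g(b)$, and differentiate it in $z$ and $a$ by Cauchy's formula. By \eqref{Four}, the coefficients $d_X(n)$ are obtained from the second series by integrating against $\widehat g(b)$ and applying $c(\vartheta+\partial/\partial a)$ at $a=0$. In particular
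\begin{equation}\label{bdd}
\sum_nd_X(n)^2n^{-1-y/\LL}\ll1.
\end{equation}

When both series are of the first kind, the limit in \eqref{Lap} is $\exp(z_1z_2/y^2)$. Hence
\begin{equation}\label{rr}
\sum_n\frac{r_j(n)r_l(n)}{n^{1+y/\LL}}\to
\begin{cases}j!\,y^{-2j},&j=l,\\0,&j\ne l.\end{cases}
\end{equation}
For $j\ge1$ we recognise $j!\,y^{-2j}$ as the Laplace transform of $j!\,\alpha^{2j-1}/(2j-1)!$.

When there is one series of each kind, the limit is $e^{z\Pi}$, where
\[
\Pi=\frac1{b+y}-\frac1{a+y}.
\]
Put $E(u,v)=e^{c(v-u)}J_0(2c\sqrt{uv})$. For large $y$, termwise integration of the series for $J_0$ gives
\begin{align*}
(a-b)\int_0^\infty\!\!\int_0^\infty E(u,v)e^{-(b+y)u-(a+y)v}\,dv\,du
&=\frac{a-b}{(b+y+c)(a+y-c)+c^2}\\
&=\frac\Pi{1+c\Pi}.
\end{align*}
Let $E_j$ be the homogeneous part of $E$ of degree $j$. On comparing powers of $c$, we see that replacing $E$ by $E_{j-1}$ on the left produces $(-c)^{j-1}\Pi^j$. This is an identity of rational functions, and so it holds for all $y>0$.

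The operations which lead to $d_X(n)$ transform $(a-b)e^{-bu-av}$ into $K(u,v)$. Therefore, for $j\ge1$,
\begin{equation}\label{rx}
(-c)^{j-1}\sum_n\frac{r_j(n)d_X(n)}{n^{1+y/\LL}}\to
\int_0^\vartheta\!\!\int_0^\infty E_{j-1}(u,v)K(u,v)e^{-y(u+v)}\,dv\,du.
\end{equation}
For $j=0$ the sum is simply $d_X(1)=c\vartheta$.

By \eqref{bdd}, \eqref{rr} and Cauchy's inequality, the sums in \eqref{rr} and \eqref{rx} remain bounded when absolute values are inserted. Any continuous function of compact support on $[0,\infty)$ can be approximated to within $\ep e^{-\alpha}$ by a linear combination of $e^{-\alpha},e^{-2\alpha},\ldots$. Thus \eqref{rr} and \eqref{rx} also determine the limits of the sums in \eqref{diag}.

Finally we sum over $j$, using \eqref{filter} and \eqref{series}. This gives
\[
\int\phi^2\,dm_{SS}=c^2\vartheta^2\phi(0)^2+\eta^2\sum_{j\ge1}\frac{j!\,c^{2j-2}}{(2j-1)!}\int_0^1\phi(\alpha)^2\alpha^{2j-1}\,d\alpha
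\]
and
\[
\int\phi\,dm_{SX}=c^2\vartheta^2\phi(0)+\eta\int_0^\vartheta\!\!\int_0^{1-u}\phi(u+v)E(u,v)K(u,v)\,dv\,du.
\]
These formulae hold for every real smooth $\phi$ with compact support in $(-\infty,1)$. This proves Lemma \ref{L3}, and with it Theorem 1.

\begin{thebibliography}{99}

\bibitem{AF} L. Alp\"oge and R. Furman, \emph{More than two thirds of the zeta zeros are simple and on the critical line}, arXiv:2608.13637.

\bibitem{AT} N. Andersen and J. Thorner, \emph{Zeros of $\mathrm{GL}_2$ $L$-functions on the critical line}, Forum Math. \textbf{33} (2021), 477--491.

\bibitem{Be} D. Bernard, \emph{Modular case of Levinson's theorem}, Acta Arith. \textbf{167} (2015), 201--237.

\bibitem{Bo} A. R. Booker, \emph{Simple zeros of degree 2 $L$-functions}, J. Eur. Math. Soc. \textbf{18} (2016), 813--823.

\bibitem{Br} H. Brezis, \emph{New questions related to the topological degree}, in The unity of mathematics, Progr. Math. \textbf{244}, Birkh\"auser, 2006, 137--154.

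\bibitem{BHB} H. M. Bui and D. R. Heath-Brown, \emph{On simple zeros of the Riemann zeta-function}, Bull. London Math. Soc. \textbf{45} (2013), 953--961.

\bibitem{CG} J. B. Conrey and A. Ghosh, \emph{Simple zeros of the Ramanujan $\tau$-Dirichlet series}, Invent. Math. \textbf{94} (1988), 403--419.

\bibitem{CGG} J. B. Conrey, A. Ghosh and S. M. Gonek, \emph{Simple zeros of the Riemann zeta-function}, Proc. London Math. Soc. \textbf{76} (1998), 497--522.

\bibitem{dF} A. de Faveri, \emph{Simple zeros of $\mathrm{GL}(2)$ $L$-functions}, arXiv:2109.15311.

\bibitem{FGL} D. W. Farmer, S. M. Gonek and Y. Lee, \emph{Pair correlation of the zeros of the derivative of the Riemann $\xi$-function}, J. London Math. Soc. \textbf{90} (2014), 241--269.

\bibitem{La} J. C. Lagarias, \emph{Hilbert spaces of entire functions and Dirichlet $L$-functions}, in Frontiers in number theory, physics, and geometry I, Springer, 2006.

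\bibitem{Le} N. Levinson, \emph{More than one third of zeros of Riemann's zeta-function are on $\sigma=1/2$}, Adv. Math. \textbf{13} (1974), 383--436.

\bibitem{MN} M. B. Milinovich and N. Ng, \emph{Simple zeros of modular $L$-functions}, Proc. London Math. Soc. \textbf{109} (2014), 1465--1506.

\bibitem{M} H. L. Montgomery, \emph{The pair correlation of zeros of the zeta function}, Proc. Sympos. Pure Math. \textbf{24} (1973), 181--193.

\bibitem{MP} M. R. Murty and A. Perelli, \emph{The pair correlation of zeros of functions in the Selberg class}, Int. Math. Res. Not. (1999), 531--545.

\bibitem{X} Y. Xu, \emph{Simple zeros of the Riemann zeta-function: a local multiplicity test and long mixed moments}, arXiv:2611.34546.

\bibitem{Y} M. P. Young, \emph{A short proof of Levinson's theorem}, Arch. Math. \textbf{95} (2010), 539--548.

\end{thebibliography}

\end{document}
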